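\documentclass[11pt]{article}
\usepackage{times,amsmath,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\PPAD}{\textbf{PPAD}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Para}[1]{\medskip\noindent{\bf #1.}}

\title{\bf A Dichotomy for Equilibria of Network Games:\\
Best Responses Converge, or the Problem is PPAD-Hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the complexity of approximating equilibria in directed network games. Each player chooses a point of a fixed convex set, and her best response is given by a rule applied to weighted averages of the players' choices and of constants.

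Our main theorem is a dichotomy for every family of rules that are single-valued almost everywhere, in every fixed dimension, with no assumption of linearity or smoothness. Either slightly perturbed best-response dynamics reach an $\eps$-equilibrium of every network in time polynomial in its size and $1/\eps$, or finding an $\eps$-equilibrium is \PPAD-hard for a constant $\eps$. One distributed protocol is therefore a universal algorithm for these games: unless \PPAD\ is in \textbf{FP}, it is fast on every family that has any polynomial-time approximation scheme.

The boundary is spectral. A family is hard exactly when its rules can be composed into a map with an unstable fixed point at which the spectral radius of the Jacobian is not an eigenvalue. On the easy side, all unbounded amplification is controlled by order-preserving components. In this sense, monotonicity and nonexpansiveness account for all tractable cases.
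\end{abstract}

\section{Introduction}

Poplawski, Rajaraman, Sundaram and Teng~\cite{PRST} showed that a very simple local rule can make equilibria hard to find. They introduced preference games, proved them \PPAD-hard, and deduced the same for fractional BGP and for fractional network formation. They also observed that their result makes fast convergence of a known distributed routing protocol unlikely, and they closed by asking for a general understanding of fractional equilibria. Many more games have since been proved hard, each with its own gadgets. Here we determine which local rules cause hardness, and show that all the others allow the players to find an equilibrium by themselves.

\textbf{Network games.} Suppose that each resident of a town decides how much of a snowy morning to spend shoveling. She looks at a weighted average $z$ of the efforts of certain other people, including the town's own crew, and responds with effort $g(z)$. In general a choice may be a vector, such as a mixed strategy or a split of traffic among routes, and a player may watch several averages. The rules are fixed, and the network is the input. The basic player in the gadgets of~\cite{PRST} is of this kind: she keeps weight $\max(0,1-2z)$ for herself, where $z$ is the average weight kept by two others.

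\textbf{Best-response dynamics.} The obvious protocol has every player move gradually toward her current best response. There are two classical reasons for such a process to settle. The rules may be nonexpansive, as in Banach's theorem, or they may preserve an order, as in Tarski's. When the protocol oscillates, one might still hope that a centralized algorithm can do better.

\subsection{Our Contributions}

We ask two questions about an arbitrary family of rules.
\begin{enumerate}
\item When is it hard to approximate an equilibrium?
\item When it is not hard, what algorithm works, and why?
\end{enumerate}
Section~\ref{sec:def} divides all families into \emph{wild} and \emph{tame} ones by a condition on eigenvalues, and states the dichotomy as Theorem~\ref{thm:main}. The wild families answer the first question.
\begin{itemize}
\item For every wild family, finding an $\eps$-equilibrium is \PPAD-hard for some constant $\eps>0$. If players may also copy an average, then there is a network on which the dynamics oscillate forever (Section~\ref{sec:hard}).
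\end{itemize}
The second question has a single answer for all remaining families.
\begin{itemize}
\item A family is tame if and only if its Jacobians have a common block triangular form in which the order-preserving diagonal blocks bound all the diagonal blocks (Section~\ref{sec:structure}).
\item For every tame family, best-response dynamics with small trembles and a small random bias converge, and reach an $\eps$-equilibrium in polynomial time (Section~\ref{sec:converge}). For efficiently computable rules this gives a deterministic fully polynomial-time approximation scheme (Section~\ref{sec:fptas}).
\end{itemize}
In particular, one network on which the dynamics persistently fail is already a proof of \PPAD-hardness. No gadgets need to be designed.

\subsection{Related Work}

The class \PPAD\ is due to Papadimitriou~\cite{Pap}. Hardness of Nash equilibria was proved in~\cite{DGP,CDT}, and for constant accuracy in games on graphs by Rubinstein~\cite{Rub}. The results of~\cite{PRST} were extended to further fractional stability problems in~\cite{KPRST}. Later work treats other particular rules, sometimes with sharp constants~\cite{PP,DFHM,KM}. We reduce from the Pure-Circuit problem of Deligkas, Fearnley, Hollender and Melissourgos~\cite{DFHM}.

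The closest general hardness theorem we know is that of Chen, Paparas and Yannakakis~\cite{CPY}. They show that any family of utilities that can form a non-monotone market becomes \PPAD-hard when linear utilities are added. Their condition is sufficient, whereas ours comes with a matching algorithm. Complete classifications are known for discrete problems, including Boolean satisfiability~\cite{Sch} and the stability of Boolean networks~\cite{MS,Fed}. On the algorithmic side, Parise and Ozdaglar~\cite{PO} give sufficient conditions for best-response dynamics to converge in games with local aggregates. Hirsch~\cite{Hir} proved that cooperative irreducible systems approach equilibrium from almost every starting point. Our use of randomness is in the spirit of his theorem, but gives a polynomial time bound.

Several ingredients have classical sources. Averaging shifted copies of a discontinuous gate comes from~\cite{DGP}. Rescaling iterates at a repelling fixed point goes back to Poincar\'e. Converses to the Perron--Frobenius theorem were studied by Benoist~\cite{Ben} and Protasov~\cite{Pro}, and arguments by minimal rank are standard for matrix semigroups~\cite{RR}. The decay estimate in Section~\ref{sec:converge} adapts a lemma of Coppel~\cite{Cop}. We prove the versions that we need.

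\section{Definitions}\label{sec:def}

\subsection{Network Games}

Fix a compact convex set $X\subset\R^d$ with nonempty interior. We normalize it to have diameter at most $1$ and to contain $0$ in its interior. Vector norms $|\cdot|$ are Euclidean, $\|\cdot\|$ is the operator norm, and $\rho$ is the spectral radius. For $z\in X^k$, let $B_\eps(z)$ be the set of $y\in X^k$ with $|y_i-z_i|\le\eps$ for all $i$.

A \emph{rule} of arity $k\ge1$ assigns to each $z\in X^k$ a nonempty convex set $R(z)\subseteq X$. We require that $R$ have closed graph and be single-valued almost everywhere, and we write $g$ for a measurable selection of $R$. Every continuous map $X^k\to X$ is a rule. The identity map is the \emph{copying rule}. The mixed best response of a player with finitely many actions is also a rule, provided that no two of her actions have identical payoff functions. Several kinds of strategy set can be accommodated by letting $X$ be their product.

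A \emph{mix} is a convex combination of variables and a constant point of $X$. Let $\Gamma$ be a family of rules. A \emph{$\Gamma$-network} has $n$ players, and player $v$ chooses $x_v\in X$. She has a rule $R_v\in\Gamma$ of arity $k_v$, and a list $z_v(x)$ of $k_v$ mixes of $x_1,\dots,x_n$. The \emph{size} of the network is $N=\sum_v k_v$. By Kakutani's theorem there is an \emph{equilibrium}, that is, a profile with $x_v\in R_v(z_v(x))$ for all $v$. A profile is an \emph{$\eps$-equilibrium} if
\[
\operatorname{dist}\bigl(x_v,\ \conv R_v(B_\eps(z_v(x)))\bigr)\le\eps\qquad\text{for all }v.
\]
For Lipschitz rules this is the usual condition $|x_v-g_v(z_v(x))|=O(\eps)$. Suppose instead that $\Gamma$ consists of the best responses for finitely many Lipschitz payoff functions, each concave in the player's own choice. Then an $\eps$-equilibrium has regret $O(\eps)$. Conversely, by compactness, sufficiently small constant regret implies an $\eps$-equilibrium. Both sides of the dichotomy thus apply to additive approximate Nash equilibria.

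\subsection{Best-Response Dynamics}

Fix a smooth probability density $\beta$ on $\R^d$ supported in $X$. For $0<\eta\le1/2$, the \emph{smoothed rule} is
\[
g^\eta(z)=\mathbb{E}\,g\bigl((1-\eta)z+\eta\xi\bigr)
=\eta^{-dk}\int_{X^k}g(y)\prod_{i=1}^k\beta\Bigl(\frac{y_i-(1-\eta)z_i}{\eta}\Bigr)dy,
\]
where $\xi_1,\dots,\xi_k$ are independent with density $\beta$. The integral is smooth on all of $\R^{dk}$, and its first two derivatives are bounded by $\poly(k,1/\eta)$. Given \emph{biases} $\theta_v\in X$, the \emph{dynamics} are
\begin{equation}\label{eq:flow}
\dot x_v=H_v(x):=(1-\eta)\,g_v^\eta(z_v(x))+\eta\theta_v-x_v .
\end{equation}
They preserve $X^n$. By \emph{random biases} we mean points drawn once, uniformly from $\frac12X$, after the starting point is fixed. They may be either independent or all equal.

The target $H_v(x)+x_v$ is within $\eta$ of $\conv R_v(B_\eta(z_v(x)))$. Hence, for $\eta=\eps/2$, every $x\in X^n$ with $|H(x)|\le\eps/2$ is an $\eps$-equilibrium.

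In computational statements all mixes have rational data. Call $\Gamma$ \emph{effective} if it is finite, $X$ is a rational polytope, and $g^\eta(z)$ can be computed to accuracy $\tau$ in time polynomial in $1/\eta$, $1/\tau$ and the length of $z$. With a standard bump function $\beta$, Riemann sums show that this holds for polynomial-time computable Lipschitz rules, and for the best responses above when payoffs are rational.

\subsection{Tame and Wild Families}

Let $\cP$ be the smallest class of maps $X^m\to X$, $m\ge1$, that contains the projections, the constants and all smoothed rules of $\Gamma$, and is closed under convex combinations, composition and uniform limits. Its members are the \emph{composites}. They are continuous, and they include every continuous rule of $\Gamma$. Adding the copying rule to $\Gamma$ does not change $\cP$.

\begin{definition}
A square matrix $S$ is \emph{Perron} if $\rho(S)$ is an eigenvalue of $S$. The family $\Gamma$ is \emph{wild} if some composite $f:X\to X$ has an interior fixed point $a$, near which it is $C^2$, such that $\rho(Df(a))>1$ and $Df(a)$ is not Perron. Otherwise $\Gamma$ is \emph{tame}.
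\end{definition}

\begin{theorem}\label{thm:main}
Let $\Gamma$ be any family of rules on $X$, finite or infinite.
\begin{enumerate}
\item[(a)] If $\Gamma$ is wild, there is a constant $\eps>0$ for which finding an $\eps$-equilibrium of a $\Gamma$-network is \PPAD-hard. Finitely many rules, and mixes of boundedly many players, suffice. If $\Gamma$ is effective, the problem is \PPAD-complete.
\item[(b)] If $\Gamma$ is wild and contains the copying rule, then some network \emph{oscillates}: there are a starting point and $\eps,T>0$ such that, for all sufficiently small $\eta$ and all biases, $x(t)$ is not an $\eps$-equilibrium at any time $t\ge T$.
\item[(c)] If $\Gamma$ is tame, there is a polynomial $P=P(N,1/\eta,1/\gamma)$ such that for every network and starting point, with probability at least $1-\gamma$ over random biases,
\[
|H(x(t))|\le P\,e^{-\sqrt t/P}\qquad\text{for all }t\ge0.
\]
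Thus $x(t)$ converges and, for $\eta=\eps/2$, it is an $\eps$-equilibrium at all times beyond $\poly(N,1/\eps,1/\gamma)$.
\item[(d)] If $\Gamma$ is tame and effective, an $\eps$-equilibrium can be computed deterministically in time polynomial in the input length and $1/\eps$.
\end{enumerate}
\end{theorem}

\begin{corollary}
Let $\Gamma$ contain the copying rule. Then the dynamics converge in polynomial time, as in (c), if and only if no network oscillates. If $\Gamma$ is effective and \PPAD\ is not in \textbf{FP}, these conditions are also equivalent to the existence of a polynomial-time approximation scheme, and to the existence of a fully polynomial one.
\end{corollary}

For example, the rule $\max(0,1-\lambda z)$ on $[0,1]$ has slope $-\lambda$ at its fixed point, so it is wild for $\lambda>1$. It is tame for $0\le\lambda\le1$, since all composites are then nonexpansive in the maximum norm. The rule from preference games is the case $\lambda=2$. For a two-dimensional example, the logit response with parameter $\lambda$ in rock-paper-scissors with payoffs $0,\pm1$ has eigenvalues $\pm i\lambda/\sqrt3$ at the uniform strategy. It is therefore wild for $\lambda>\sqrt3$.

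Both halves of the proof study the set of matrices
\[
\cS=\{Df(0): f\in\cP\text{ unary},\ f(0)=0,\ f\text{ is }C^2\text{ near }0\}.
\]
It is convex, is closed under products, and contains $0$ and $I$. Its linear span $\cA$ is therefore an algebra.

\begin{lemma}\label{lem:center}
There is $\kappa>0$ such that, if a unary composite $f$ is $C^2$ near $a\in(1-s)X$, where $0<s\le1$, then $\kappa s\,Df(a)\in\cS$. In particular $Df(a)\in\cA$.
\end{lemma}
\begin{proof}
Choose $\kappa\in(0,1)$ with $-\kappa X\subseteq(1-\kappa)X$. The maps $z\mapsto a+sz$ and $y\mapsto\kappa(y-f(a))$ are mixes. Hence $\kappa(f(a+sz)-f(a))$ is a composite that fixes $0$.
\end{proof}

\section{Hardness of Finding Equilibria}\label{sec:hard}

In this section $\Gamma$ is wild. We move the origin to the fixed point $a$ in the definition, and define $\cS$ and $\cA$ there. We will show that, at small scales and along one line, composites can compute every bounded continuous function. Their outputs will stay at that small scale for \emph{all} inputs. This second property rules out spurious equilibria elsewhere in $X$.

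\subsection{Amplifiers}

Let $\cL=\{A: tA\in\overline{\cS}\text{ for all }t\in\R\}$. Since $\overline\cS$ is closed, convex and closed under products, $\cL$ is a two-sided ideal of $\cA$, and $\overline\cS+\cL=\overline\cS$.

\begin{lemma}\label{lem:line}
The ideal $\cL$ contains a nonzero idempotent.
\end{lemma}
\begin{proof}
Take $S\in\cS$ that is not Perron and has $\rho(S)>1$. After scaling it down, we may assume that its eigenvalues of largest modulus lie outside the unit circle and all others lie inside. Let $E$ be the real spectral projection for the former, and let $\cB$ be the span of $\{S^mE:m\ge0\}$. This is an algebra with unit $E$, in which $SE$ is invertible.

We claim that $0$ is interior to $\conv\{S^mE:m\ge 0\}$ in $\cB$. Otherwise some nonzero functional $\lambda$ on $\cB$ has $\lambda(S^mE)\ge0$ for all $m$. The series $\sum_m\lambda(S^mE)t^m$ represents a nonzero rational function that vanishes at infinity, so it has a pole. Its coefficients are nonnegative, so by Pringsheim's theorem it has a positive pole. But its poles are reciprocals of eigenvalues of largest modulus, and none of those is positive. This proves the claim.

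Consequently, for some $m_0$, the set $\conv\{S^iE:i\le m_0\}$ is a neighborhood of $0$ in $\cB$. Fix $t\in\R$. Since $t(SE)^{-m}\to0$, for large $m$ it equals $q_m(S)E$, where $q_m(S)$ is a convex combination of $I,S,\dots,S^{m_0}$. Then $S^mq_m(S)\in\cS$, and
\[
S^mq_m(S)=tE+S^m(I-E)q_m(S)\longrightarrow tE. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:amp}
There are a vector $w$ and a functional $\ell$ with $\ell w=1$ and $w\ell\in\cL$, numbers $\delta_j\to0$ in $(0,1]$, unary composites $p_j$, and a smooth map $\varphi:\R^d\to X$ such that $p_j(\delta_jz)\to\varphi(z)$ uniformly on compact sets, and $\sigma(t)=\ell\varphi(tw)$ satisfies $\sigma'(0)\ne0$.
\end{lemma}
\begin{proof}
Let $E$ be a nonzero idempotent of least rank in $\cL$, and let $Y$ be its range. Within this proof we use an inner product for which $E$ is orthogonal.

\Para{Doubling} The convex sets $\cS$ and $\overline\cS$ have the same nonempty interior in $\cA$, and that interior is invariant under adding $\cL$. Since $0\in\cS$, there is an interior point $S_0$ with $\|S_0\|\le1$. The matrix
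\[
S=2E+(I-E)S_0(I-E)
\]
lies in $S_0+\cL$, hence in $\cS$. It satisfies $\|S\|=2$ and $(S/2)^j\to E$. Choose a composite $f$ witnessing $S\in\cS$, and $K>0$ with $|f(x)-Sx|\le K|x|^2$ on $X$.

Let $z\in X$ with $|z|\le1/(2K)$, and put $x_i=f^i(2^{-j}z)$. We claim that $|x_i-S^ix_0|\le2K4^{i-j}|z|^2$ for $i\le j$. If this holds for all $l<i$, then $|x_l|\le2^{l-j+1}|z|$ for those $l$, and so
\[
|x_i-S^ix_0|\le\sum_{l<i}2^{i-1-l}K|x_l|^2\le2K4^{i-j}|z|^2 .
\]
In particular, $q_j(z)=f^j(2^{-j}z)$ satisfies
\begin{equation}\label{eq:koenigs}
|q_j(z)-(S/2)^jz|\le2K|z|^2 .
\end{equation}

\Para{A bounded limit} Let $b$ be a fixed smooth bump density, rescaled to have support in a ball of small radius $s$ about $0$. Put $\delta_j=2^{1-j}$ and
\[
p_j(x)=\int f^j(x/2+2^{-j}y)\,b(y)\,dy .
\]
This is a uniform limit of convex combinations of composites, so it is a composite. The maps $\varphi_j(z)=p_j(\delta_jz)=\int q_j(z+y)b(y)\,dy$ are smooth on domains that exhaust $\R^d$. Their derivatives of each order are bounded uniformly in $j$, because $q_j$ takes values in $X$. Their Jacobians lie in $\cA$ by Lemma~\ref{lem:center}. Putting the derivative on $b$ and using \eqref{eq:koenigs} gives $D\varphi_j(0)=(S/2)^j+O(s)$.

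Fix $s$ small. By the Arzel\`a--Ascoli theorem, we may pass to a subsequence that converges locally uniformly, together with its derivatives, to a smooth $\varphi:\R^d\to X$. Then $D\varphi\in\cA$ everywhere and $\|D\varphi(0)-E\|\le1/2$.

\Para{The rank is one} The map $\psi=E\varphi|_Y:Y\to Y$ is bounded. Its Jacobians lie in the algebra $\cE=E\cA E$, and $D\psi(0)$ is invertible. Since $\cE\subseteq\cL$, its only idempotents are $0$ and $E$. A finite-dimensional real algebra with this property is local, so its quotient by its radical is $\R$, $\mathbb{C}$ or the quaternions.

In the last two cases, take a simple quotient $Y/Y'$ of the $\cE$-module $Y$. It has a complex structure that commutes with $\cE$. All Jacobians of $\psi$ preserve $Y'$, so $\psi$ induces a map on $Y/Y'$. That map is bounded and holomorphic, hence constant by Liouville's theorem. This contradicts the invertibility of $D\psi(0)$.

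So the quotient is $\R$. In a suitable basis of $Y$, every member of $\cE$ is then lower triangular with equal diagonal entries. If $\dim Y\ge2$, it follows that $\psi_1$ depends only on $y_1$ and that $\partial\psi_2/\partial y_2=\psi_1'(y_1)$. Thus $\psi_2$ has constant nonzero slope along the $y_2$-axis, which contradicts boundedness. Hence $E=w\ell$ has rank one, and $\sigma'(0)=D\psi(0)\neq0$.
\end{proof}

\subsection{Simulating Arbitrary Functions}

A sequence of $m$-ary composites $F_j$ \emph{simulates} a continuous function $F:\R^m\to\R$ if
\begin{equation}\label{eq:sim}
\delta_j^{-1}F_j(\delta_jz_1,\dots,\delta_jz_m)\longrightarrow F(\ell z_1,\dots,\ell z_m)\,w
\end{equation}
uniformly on compact subsets of $\R^{dm}$. We use Hornik's theorem~\cite[Theorem 2]{Hor}: if $\sigma:\R\to\R$ is continuous, bounded and nonconstant, then the linear combinations of the functions $\sigma(a\cdot u+b)$ are uniformly dense in the continuous functions on any compact subset of $\R^m$.

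\begin{lemma}\label{lem:universal}
Every bounded continuous $F:\R^m\to\R$ has a simulation with $\sup_{X^m}|F_j|=O(\delta_j)$.
\end{lemma}
\begin{proof}
The functions that have simulations are closed under convex combinations, and under composition because $\ell w=1$. A diagonal argument shows that they are also closed under locally uniform limits. The constant $c$ is simulated by $\delta_jcw$. To simulate $u\mapsto cu$, take composites fixing $0$ whose Jacobians at $0$ tend to $cw\ell$. Each such $f$ has $\delta_j^{-1}f(\delta_jz)\to Df(0)z$, so a diagonal argument applies again. Thus all affine functions have simulations.

If $G_j$ simulates $G$ and $A_j$ simulates an affine function $A:\R\to\R$, then by Lemma~\ref{lem:amp} the composites
\begin{equation}\label{eq:confine}
x\longmapsto A_j\bigl(\delta_j\,p_j(G_j(x))\bigr)
\end{equation}
simulate $A\circ\sigma\circ G$. By Hornik's theorem, every continuous function has a simulation.

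Finally, $\sigma$ is strictly monotone near $0$. So a bounded continuous $F$ can be written as $A\circ\sigma\circ G$ with $A$ affine and $G$ continuous. In \eqref{eq:confine} the argument of $A_j$ lies in $\delta_jX$ for every $x$. The value is therefore $O(\delta_j)$, by \eqref{eq:sim} for $A$.
\end{proof}

\subsection{Gadgets}

A \emph{gadget} is an acyclic $\Gamma$-network whose mixes may also use $m$ input variables, together with one further mix, called its \emph{output}.

\begin{lemma}\label{lem:gadget}
For every composite $f:X^m\to X$ and every $\tau>0$, there are a gadget and $\eps,T>0$ with the following property. For each $a\in X^m$, the output is within $\tau$ of $f(a)$ in both of these situations:
\begin{enumerate}
\item[(i)] the inputs equal $a$, and the players are in $\eps$-equilibrium;
\item[(ii)] during the last $T$ units of time the inputs stayed in $B_\eps(a)$, and the players followed \eqref{eq:flow} with $\eta\le\eps$ and arbitrary biases.
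\end{enumerate}
\end{lemma}
\begin{proof}
Projections and constants need no players. Let $f=g^{\eta_0}$ be a smoothing of the rule $R$. Partition $X^k$ into finitely many measurable cells $Q$ of diameter at most $\eps$, and choose $\xi_Q\in Q$. For each cell, create a player with rule $R$ who watches $(1-\eta_0)z+\eta_0\xi_Q$, where $z$ is the input. The output is $\sum_Q\Pr[\xi\in Q]\,x_Q$. Put $T=\ln(1/\eps)$.

For $\xi\in Q$, write $y=(1-\eta_0)a+\eta_0\xi$. In situation (i), $x_Q$ is within $\eps$ of the convex set $\conv R(B_{3\eps}(y))$. In situation (ii), her target stays within $\eps$ of this set, so $x_Q$ ends within $\eps+e^{-T}=2\eps$ of it. Let $\omega_\eps(y)$ be the diameter of the set. In both situations $|x_Q-g(y)|\le2\eps+\omega_\eps(y)$. Averaging over $\xi$ bounds the error of the output by
\[
2\eps+\bigl(\eta_0^{-d}\max\beta\bigr)^k\int_{X^k}\omega_\eps(y)\,dy ,
\]
which does not depend on $a$. Since $R$ has closed graph and is single-valued almost everywhere, $\omega_\eps\to0$ almost everywhere as $\eps\to0$. The bound tends to $0$ by dominated convergence.

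The property in the lemma passes to uniform limits, and it passes to convex combinations by mixing outputs. For a composition, first choose the outer gadget with accuracy $\tau/2$. Then choose inner gadgets whose errors are below the outer $\eps$ and change the outer function by at most $\tau/2$. Substitute their outputs for the outer inputs, take the least $\eps$, and add the waiting times.
\end{proof}

For situation (i) we may assume rational data, by perturbing the mixes slightly and halving $\eps$.

\subsection{PPAD Hardness}

An instance of \emph{Pure-Circuit} is a set of nodes, each of which is the output of exactly one gate. A solution gives every node a value in $\{0,1,\bot\}$, subject to the following conditions. A NOR gate outputs $1$ if both its inputs are $0$, and outputs $0$ if either input is $1$. A PURIFY gate has one input and two outputs. At least one of its outputs is in $\{0,1\}$, and if its input is in $\{0,1\}$ then both outputs equal the input. Finding a solution is \PPAD-complete~\cite[Theorem 2.1]{DFHM}.

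\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Let $r_{a,b}$ be $0$ below $a$, be $1$ above $b$, and be linear in between. We represent the output of NOR by $1-r_{1/4,3/4}(\max(u,u'))$, and the two outputs of PURIFY by $r_{1/4,1/2}(u)$ and $r_{1/2,3/4}(u)$.

Lemma~\ref{lem:universal} gives simulations of these three functions with $|F_j|\le C_0\delta_j$. Fix $\tau\in(0,1]$ with $2\tau\|\ell\|\le1/10$. Fix $j$ so large that, with $\delta=\delta_j$, the ball of radius $(C_0+2)\delta$ about $0$ lies in $X$, and the error in \eqref{eq:sim} is at most $\tau$ when all $|z_i|\le C_0+1$. Take rational gadgets of accuracy $\tau\delta$ for the three composites, with a common $\eps$. These choices depend only on $\Gamma$.

\Para{Wiring} For each node $i$ of the instance, take a copy of the appropriate gadget and call its output $o_i$. Its inputs are to be the values $o_{i'}$ at the input nodes of its gate. This description may be circular, because an output mix can put weight directly on the inputs. However, that weight is less than $1$. Otherwise, with all inputs equal to any $a\in X$, the output would be $a$, whereas at equilibrium it has norm at most $(C_0+1)\delta$.

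So the equations for the $o_i$ form a contraction, and they determine each $o_i$ as a mix of the players. Substitute the equations into themselves a constant number of times, and replace the remaining occurrences of the $o_{i'}$ by a fixed rational point of $X$. This approximates each $o_i$ within $\eps/2$ by a mix of boundedly many players. We use these approximations as the inputs of the gadgets.

\Para{Decoding} In an $(\eps/2)$-equilibrium of the resulting network, every gadget is in $\eps$-equilibrium with respect to the exact values $o_{i'}$. Hence $|o_i|\le(C_0+1)\delta$ for all $i$. The estimate \eqref{eq:sim} therefore applies at every gate. It shows that $u_i=\ell o_i/\delta$ is within $1/10$ of the representing function evaluated at the input values $u_{i'}$.

Compute each $u_i$ to within $1/20$. Assign $0$ if the result is at most $1/5$, assign $1$ if it is at least $4/5$, and assign $\bot$ otherwise. A node assigned $0$ has $u_i\le1/4$, and a node assigned $1$ has $u_i\ge3/4$. A node whose representing function equals $0$ or $1$ is assigned that value. Also, for every $u$, either $r_{1/4,1/2}(u)=1$ or $r_{1/2,3/4}(u)=0$. So all gates are satisfied.

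For effective $\Gamma$, it suffices to find an approximate fixed point of $x\mapsto x+H(x)$ on $X^n$, with fixed rational biases. This map is efficiently approximable and has a polynomial Lipschitz constant, so the problem lies in \PPAD~\cite{Pap}.
\end{proof}

\subsection{Oscillation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Choose a bounded continuous $F=(F^1,F^2):\R^2\to\R^2$ that equals $(-u_2,u_1)+2u/|u|$ on the annulus $1\le|u|\le3$. The field $F(u)-u$ has norm at least $1$ there. Its radial component is $1$ on the inner circle and $-1$ on the outer circle. For a small constant $\tau$, choose $C_0\ge2|w|$, the scale $\delta$, and gadgets for $F^1$ and $F^2$ as above, with parameters $\eps$ and $T$.

Create two copying players, whose choices $x_1,x_2$ are the inputs of both gadgets. Player $i$ watches $(1-\alpha)x_i+\alpha o_i$, where $o_i$ is the output of the gadget for $F^i$. Start at $(x_1,x_2)=(2\delta w,0)$, and let $\eta\le\alpha\tau\delta$. Then
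\[
|\dot x_i-\alpha(o_i-x_i)|\le2\alpha\tau\delta,
\]
so both players have speed at most $3\alpha$. Fix $\alpha\in(0,1)$ with $3\alpha T\le\min(\eps,\tau\delta)$. The two players move by at most $\tau\delta$ before time $T$, and Lemma~\ref{lem:gadget}(ii) applies at all times $t\ge T$.

From then on $|o_i|\le(C_0+\tau)\delta$, so each $x_i$ stays in the ball of radius $(C_0+1)\delta$. Hence $u=(\ell x_1,\ell x_2)/\delta$ satisfies
\[
\ell o_i/\delta=F^i(u)+O(\tau),\qquad \dot u=\alpha\bigl(F(u)-u+O(\tau)\bigr).
\]
For small $\tau$, the point $u$ cannot leave the annulus. So one of the two players always differs from the mix she watches by at least $c\alpha\delta$, for a constant $c>0$. The profile is then not a $(c\alpha\delta/3)$-equilibrium.
\end{proof}

\section{Convergence and Approximation via Invariant Cones}

We now return to the original origin. Constants denoted by $C$ may depend on $X$ and $\Gamma$, but not on the network.

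\subsection{The Structure of Tame Families}\label{sec:structure}

Choose a maximal chain $0=W_0\subsetneq W_1\subsetneq\dots\subsetneq W_r=\R^d$ of $\cA$-invariant subspaces, and put $V_i=W_i\cap W_{i-1}^\perp$. Every $A\in\cA$ is block triangular with respect to the $V_i$. Write $A_i$ for its diagonal blocks and $\widehat A$ for its block diagonal part. The map $A\mapsto\widehat A$ is linear and multiplicative, and it does not increase norms. The matrices $A_i$, for $A\in\cA$, act irreducibly on $V_i$.

Call block $i$ \emph{ordered} if some closed convex cone $K_i\subset V_i$, with nonempty interior and containing no line, is preserved by $S_i$ for every $S\in\cS$. For each ordered block choose $w_i$ in the interior of $K_i$, and a functional $\ell_i$ that is positive on $K_i\setminus\{0\}$. Define
\[
\Lambda(A)=\sum_{i\text{ ordered}}\ell_iA_iw_i .
\]
This is a \emph{linear} functional, and it is nonnegative on $\cS$. Every nonzero matrix $M$ that preserves $K_i$ has $\ell_iMw_i>0$. By compactness, $\|S_i\|\le C\Lambda(S)$ for all $S\in\cS$ and all ordered $i$.

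\begin{theorem}\label{thm:structure}
The family $\Gamma$ is tame if and only if there is a constant $C$ such that
\begin{equation}\label{eq:dom}
\|\widehat S\|\le C\,(1+\Lambda(S))\qquad\text{for all }S\in\cS .
\end{equation}
\end{theorem}

With a single block, this says that either $\cS$ is bounded or all smoothed rules are monotone for one cone. These are the Banach and Tarski cases. With several blocks, \eqref{eq:dom} specifies how the two can be combined.

\begin{proof}
Assume \eqref{eq:dom}. Let $S=Df(a)$, where a composite $f$ is $C^2$ near an interior fixed point $a$, and suppose that $\rho(S)>1$. Lemma~\ref{lem:center}, applied to the iterates of $f$, gives $c>0$ with $cS^m\in\cS$ for all $m$. Taking $m$th roots in \eqref{eq:dom} shows that $\rho(S)=\rho(S_i)$ for some ordered block $i$. By the Perron--Frobenius theorem for cones, this number is an eigenvalue of $S_i$, and hence of $S$. So $\Gamma$ is tame.

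Conversely, let $\Gamma$ be tame. Let $\cK$ be the closure of $\{\widehat S:S\in\cS\}$, and put
\[
\cI=\{Z:\ tZ\in\cK\text{ for all }t\ge0,\ \text{ and } Z_i=0\text{ for all ordered }i\}.
\]
This is a closed convex cone contained in $\cK$, and it is closed under multiplication by $\cK$ on either side. All its members are Perron, by tameness, scaling and continuity of eigenvalues.

Suppose that \eqref{eq:dom} fails. Take a sequence with $\|\widehat S\|/(1+\Lambda(S))\to\infty$. Any limit point of $\widehat S/\|\widehat S\|$ is a nonzero member of $\cI$. Let $k$ be the least rank of a nonzero member of $\cI$.

\Para{Some member of rank $k$ is not nilpotent} Take $Z\in\cI$ of rank $k$, and $i$ with $Z_i\ne0$. The trace form on an irreducible real matrix algebra is nondegenerate, since its kernel is an ideal of nilpotent matrices. Hence $\operatorname{tr}(Z_iS_i)\neq0$ for some $S\in\cS$, and $Z\widehat S$ is as required.

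\Para{Every such member is a positive multiple of an idempotent} Let $Z$ be one, scaled so that $\rho(Z)=1$. Then $1$ is an eigenvalue. The matrices $M_t=\sum_{m\ge1}t^mZ^m$ lie in $\cI$ for $0<t<1$, and $\|M_t\|\to\infty$ as $t\to1$. Since $(I-tZ)M_t=tZ$, a limit point $M$ of $M_t/\|M_t\|$ is a nonzero member of $\cI$ with $ZM=M$. Its range lies in that of $Z$, and by the choice of $k$ the two ranges agree. Thus $Z^2=Z$.

\Para{An invariant cone} Fix an idempotent $Z\in\cI$ of rank $k$, and let $S\in\cS$. For small $t>0$, the matrix $M=Z+tZ\widehat SZ\in\cI$ has the same range as $Z$ and is invertible on it. By the previous step it acts there as a scalar. Since $M=MZ$, it is a multiple of $Z$. Hence $Z\widehat SZ=\lambda Z$ for some real $\lambda$, and $\lambda\ge0$ because this matrix is Perron.

Choose $i$ and $y\in V_i$ with $Z_iy=y\ne0$, and let $K$ be the closure of $\{tS_iy:t\ge0,\ S\in\cS\}$. This is an invariant convex cone containing $y$. It does not contain $-y$, because $Z_iK$ consists of nonnegative multiples of $y$. The subspaces $K-K$ and $K\cap(-K)$ are invariant, so by irreducibility they equal $V_i$ and $0$, respectively. Thus block $i$ is ordered, which contradicts $Z_i\ne0$.
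\end{proof}

\subsection{Convergence of the Dynamics}\label{sec:converge}

Fix a tame family, a network and a starting point. Let $\Phi(t,s)$ be the Jacobian of $x(t)$ with respect to $x(s)$, so that $\partial_t\Phi(t,s)=DH(x(t))\Phi(t,s)$ and $\Phi(s,s)=I$. By Lemma~\ref{lem:center} and continuity, the $d\times d$ blocks of $DH$ lie in $\cA$. The blocks $\Phi_{vu}$ therefore do too. We apply the hat to such $nd\times nd$ matrices block by block. It is still multiplicative and does not increase norms. A product of such matrices vanishes if at least $r$ of its factors have zero hat.

The key point is that a bounded quantity cannot have a large average derivative. Since $\Lambda$ is linear, \eqref{eq:dom} turns this into a bound on the total sensitivity of the present state to the entire past.

\begin{lemma}\label{lem:sens}
For random biases and every $t\ge0$, we have $\mathbb{E}\int_0^t\|\widehat\Phi(t,s)\|\,ds\le Cn^2/\eta$.
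\end{lemma}
\begin{proof}
Fix the biases, two players $u,v$, and a finite union of intervals $U\subseteq[0,t]$. Put $J_{vu}(U)=\int_U\Phi_{vu}(t,s)\,ds$ and $J_{vu}=J_{vu}([0,t])$. For $y\in X$, run the dynamics with $\theta_u$ replaced by $\theta_u+y/2$ at the times in $U$, and let $f(y)$ be the resulting value of $x_v(t)$.

Since $\theta_u\in\frac12X$, the expression $\theta_u+y/2$ is a mix. Each Euler step for \eqref{eq:flow} is a convex combination of composites, and the Euler scheme converges uniformly in $y$. So $f$ is a composite. It is smooth, with $Df(0)=\frac\eta2J_{vu}(U)$. Lemma~\ref{lem:center} gives $\frac{\kappa\eta}2J_{vu}(U)\in\cS$.

The same holds for the complement of $U$, so $\Lambda(J_{vu}(U))\le\Lambda(J_{vu})$. By \eqref{eq:dom},
\[
\Bigl\|\int_U\widehat\Phi_{vu}(t,s)\,ds\Bigr\|\le C\bigl(1/\eta+\Lambda(J_{vu})\bigr).
\]
Let $U$ approximate the set on which a given entry of the integrand is positive, or the set on which it is negative. Summing over entries and signs, we obtain
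\[
\int_0^t\|\widehat\Phi_{vu}(t,s)\|\,ds\le C\bigl(1/\eta+\Lambda(J_{vu})\bigr).
\]
Now $\eta J_{vu}=\partial x_v(t)/\partial\theta_u$. If the biases are all equal to $\theta$, then $\eta\sum_uJ_{vu}=\partial x_v(t)/\partial\theta$. Integration along lines shows that a partial derivative of a smooth $X$-valued function has average $O(1)$ over the convex body $\frac12X$. In either case, linearity of $\Lambda$ gives $\mathbb{E}\sum_u\Lambda(J_{vu})\le Cn/\eta$. Summing over $u$ and $v$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
Let $L=\poly(N,1/\eta)$ be at least $1$, bound $|H|$ on $X^n$, and bound the first two derivatives of $H$. Put $t_m=m/L$. Over a time interval of length at most $1/L$, the matrix $\Phi$ has norm at most $e$. Hence
\[
M_m:=\sum_{i=0}^m\|\widehat\Phi(t_m,t_i)\|\le1+eL\int_0^{t_m}\|\widehat\Phi(t_m,s)\|\,ds .
\]
By Lemma~\ref{lem:sens}, $\mathbb{E}M_m\le\mu$ for all $m$, where $\mu=\poly(N,1/\eta)$. Put $B=3\mu/\gamma$. By Markov's inequality, $\sum_{m\ge1}m^{-3/2}M_m\le B$ with probability at least $1-\gamma$. We assume this event from now on. It gives
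\begin{equation}\label{eq:good}
M_1+\dots+M_m\le Bm^{3/2}\qquad\text{for all }m\ge1 .
\end{equation}

\Para{Growth is polynomial} By \eqref{eq:good}, $\|\widehat\Phi(t,s)\|\le e^2B(1+Lt)^{3/2}$ for $0\le s\le t$. Let $G(\tau)$ be $DH(x(\tau))$ minus its hat, so that $\|G(\tau)\|\le2L$. Variation of constants gives
\[
\Phi(t,s)=\widehat\Phi(t,s)+\int_s^t\widehat\Phi(t,\tau)G(\tau)\Phi(\tau,s)\,d\tau .
\]
When we iterate this identity, the terms with $r$ factors $G$ vanish. Since $r\le d$,
\begin{equation}\label{eq:growth}
\|\Phi(t,s)\|\le\poly(B,L,t)\qquad(0\le s\le t).
\end{equation}

\Para{The diagonal part decays} Fix an integer $a\ge0$. For $m\ge a$, put $p_m=\|\widehat\Phi(t_m,t_a)\|>0$ and $\Psi_m=\sum_{i=a}^m1/p_i$. From $p_m\le\|\widehat\Phi(t_m,t_i)\|\,p_i$ we get $\Psi_m\le M_m/p_m$. Therefore, for $m>a$,
\[
\Psi_{m-1}=\Psi_m-1/p_m\le\Psi_m\,e^{-1/M_m}.
\]
Let $q\ge1$ be an integer with $a+q\le rq$. By the Cauchy--Schwarz inequality and \eqref{eq:good}, $\sum_{m=a+1}^{a+q}1/M_m\ge q^2/(B(rq)^{3/2})$. Since $\Psi_a=1$, it follows that
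\begin{equation}\label{eq:decay}
\|\widehat\Phi(t_{a+q},t_a)\|\le\frac{M_{a+q}}{\Psi_{a+q}}\le B(rq)^{3/2}\exp\Bigl(-\frac{\sqrt q}{Br^{3/2}}\Bigr).
\end{equation}

\Para{The velocity decays} Write $\Phi(t_{rq},0)$ as the product of the $r$ matrices $\Phi(t_{iq},t_{(i-1)q})$. Split each factor into its hat and the remainder, and expand. The product of the $r$ remainders is zero. Every other term has a factor bounded by \eqref{eq:decay}, and its other factors are polynomially bounded by \eqref{eq:growth}. For a general time $t$, take $q=\lfloor Lt/r\rfloor$, at the cost of a factor $e^r$. Absorbing the powers of $t$ into the exponential gives
\[
\|\Phi(t,0)\|\le P_0\,e^{-\sqrt t/P_0},\qquad P_0=\poly(B,L).
\]
Since \eqref{eq:flow} is autonomous, $H(x(t))=\Phi(t,0)H(x(0))$. This proves the stated bound. The speed is integrable, so $x(t)$ converges.
\end{proof}

\subsection{A Deterministic Approximation Scheme}\label{sec:fptas}

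\begin{proof}[Proof of Theorem~\ref{thm:main}(d)]
Take $\eta=\eps/2$, $\gamma=1/2$, $x(0)=0$, and equal biases. The preceding proof gives a bias $\theta^*\in\frac12X$ and known bounds $T,Q=\poly(N,1/\eps)$ with the following properties. For the field $H^*$ with this bias, $|H^*(x(T))|\le\eps/8$, and $\|\Phi(t,s)\|\le Q$ for $0\le s\le t\le T$.

Enumerate a rational $\tau$-net of $\frac12X$, which has $O(\tau^{-d})$ points. For each point, run the Euler scheme with that bias up to time $T$, with step $\tau$. Evaluate the smoothed rules to accuracy $\tau$, rounding into $X$. Output the final profile whose computed speed is least.

For the net point nearest to $\theta^*$, the Euler polygon $y(t)$ satisfies $|\dot y-H^*(y)|\le\zeta$, where $\zeta=\tau\cdot\poly(N,1/\eps)$. Put $\Delta=y-x$. Taylor's theorem and variation of constants give
\[
|\Delta(t)|\le QT\Bigl(\zeta+L\sup_{s\le t}|\Delta(s)|^2\Bigr).
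\]
If $\zeta<1/(4LQ^2T^2)$, then by continuity $|\Delta|$ never reaches $2QT\zeta$. So, for a suitable inverse polynomial $\tau$, this run ends with speed at most $\eps/4$, and all speeds are computed to within $\eps/8$. The output has speed at most $\eps/2$ for its own bias, and is therefore an $\eps$-equilibrium.
\end{proof}

\section{Concluding Remarks}

For directed networks with arbitrary weights and constants, the computational question and the dynamical question have the same answer. The following problems lie beyond our proof.
\begin{itemize}
\item For a wild family, what is the best accuracy attainable in polynomial time? A general answer would require treating rules that are set-valued on open sets.
\item Is tameness decidable for finitely many piecewise linear rules? Theorem~\ref{thm:structure} characterizes it, but gives no decision procedure.
\item What is the classification when weights must be symmetric, or when averaging is not available? Symmetric weights allow potential functions, which give another reason for convergence.
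\item Our polynomial bounds have degree depending on $d$. What remains true when the dimension grows with the input, as it does for the personalized equilibria of~\cite{PRST}?
\end{itemize}

\end{document}
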